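\documentclass[a4paper,11pt,leqno]{article}
\usepackage[hmargin=2.3cm,vmargin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\setlist[enumerate,1]{(1)}
\setlist{nosep}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}
\newtheorem{construction}[definition]{Construction}
\theoremstyle{plain}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{cor}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cV}{\mathcal{V}}
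\newcommand{\fc}{\mathfrak{c}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\jac}[2]{\left[\frac{#1}{#2}\right]}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}

\begin{document}
\title{Root numbers in geometric families}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study root numbers in algebraic families of abelian varieties and of
symplectic motives over $\Q$, of any rank and with any number of parameters.
We show that the root number is the product of an Eulerian factor, the
Liouville function of a polynomial, and Jacobi symbols attached to a cycle
of codimension two. For families degenerating along a central arrangement of
rational hyperplanes, we determine the average root number unconditionally.
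In particular, root numbers are equidistributed in every hypergeometric
family of odd weight. For one-parameter families, we extend Helfgott's
theorems on elliptic curves to arbitrary rank, under hypotheses of the same
kind. The main analytic step is a uniformity theorem for the Jacobi symbol.
\end{abstract}

\tableofcontents

\section*{Introduction}

\subsection{The shape of the root number}
Let $B=F_1\cdots F_r$ be a product of pairwise non-proportional nonconstant
irreducible polynomials in $\Z[v_1,\dots,v_n]$. Let $D_i\subseteq\A^n_\Q$ be
the divisor of $F_i$ and let $U$ be the complement of $\bigcup_i D_i$. An
abelian scheme over $U$ gives, for each $v\in U(\Q)$, a root number
\[W(v)=w_\infty(v)\prod_p w_p(v)\in\{\pm1\},\]
the expected sign in the functional equation of the $L$-function of the
fiber. More generally, we allow any \emph{symplectic family} on $U$
(Definition \ref{d.family}), such as the cohomology in an odd degree of a
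smooth projective $U$-scheme. A family over an open subscheme of $\PP^{n-1}$
is included by pulling it back to $\A^n$.

Sarnak, Shin, and Templier \cite[Section 1]{SST} single out the distribution
of $W$ as an invariant that is needed to predict the low-lying zeros of a
geometric family and is not dictated by its Sato--Tate measure. They expect
it to be governed by sums of the M\"obius function over values of
polynomials. For one-parameter families of elliptic curves this was
established by Helfgott \cite{Hel}, following Rohrlich \cite{Roh}; see also
\cite{Des}. We know of no earlier general result in higher rank or with more
parameters.

The monodromy along $D_i$ provides an orthogonal representation $Q_i$ and a
square class $\chi_i$ in the function field of $D_i$ (Construction
\ref{c.inv}). For an abelian scheme, $\dim Q_i$ is the toric rank of the
N\'eron model at the generic point of $D_i$. We put
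\begin{equation}\label{e.inv}
M=\prod_{\dim Q_i\text{ odd}}F_i,\qquad
\fc=\sum_i\dv(\chi_i)\in Z^2(\A^n_\Q)/2,
\end{equation}
where $Z^2$ is the group of cycles of codimension two. Our first result says
that these two invariants account for the part of $W$ that is not Eulerian.

\begin{theorem}\label{t.shape}
Let $(G_k,H_k)_{1\le k\le s}$ be pairs of coprime nonzero polynomials in
$\Z[v_1,\dots,v_n]$ whose intersection cycles add up to $\fc$ modulo $2$.
There exists an Eulerian function $h$ such that
\[W(v)=h(v)\,\lambda(M(v))\prod_{k=1}^s\jac{G_k(v)}{H_k(v)}\]
for all $v\in\Z^n$ outside a hypersurface.
\end{theorem}

Such pairs always exist. Here $\lambda$ is the Liouville function, with
$\lambda(-m)=\lambda(m)$ and $\lambda(0)=0$, and $[x/y]$ is the Jacobi symbol
with the primes dividing $2x$ omitted \eqref{e.jacobi}. An Eulerian function
(Definition \ref{d.euler}) is a product $h_\infty\prod_p h_p$ of local signs
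in which $h_p=1$ outside an explicit subset of $\Z_p^n$ of measure
$O(p^{-2})$. The cycle $\fc$ vanishes for one-parameter families. For
$y^2=x^3+ax+b$ it is the origin, which explains the Jacobi symbol in Young's
formula \cite[Section 3]{You}.

\subsection{Averages}
The \emph{mean} of a bounded function $\varphi$ on $\Z^n$ is the limit of its
averages over $[-X,X]^n$, if this limit exists. Adapting Helfgott's
terminology, we say that $\varphi$ has \emph{strong mean zero} if
\[\sum_{v\in X\Omega,\ v\equiv a\ (\mathrm{mod}\ q)}\varphi(v)=o(X^n)\]
for every bounded box $\Omega\subseteq\R^n$ and every residue class $a$ modulo
$q$. Values on a hypersurface play no role. For a family over $\PP^{n-1}$, a
mean of $W$ is also its mean over rational points ordered by height, by
M\"obius inversion. Our main result is unconditional.

\begin{theorem}\label{t.linear}
Assume that the $F_i$ are linear forms.
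\begin{enumerate}
\item If $M\ne1$ or $\fc\ne0$, then $W$ has strong mean zero.
\item If $M=1$ and $\fc=0$, then $W$ has a mean, given by the absolutely
convergent product \eqref{e.mean}, and $W$ does not have strong mean zero.
\end{enumerate}
\end{theorem}

\begin{cor}\label{c.examples}\leavevmode
\begin{enumerate}
\item In every family of hypergeometric motives of odd weight over $\Q$, each
root number occurs for half of the parameters $t\in\Q$, ordered by height.
\item Let $k\ge2$ and $d\ge3$. The root number of the Jacobian of
$y^k=(x-v_1)\cdots(x-v_d)$ has a mean over $v\in\Z^d$. It has strong mean zero
if and only if $k$ is even.
\end{enumerate}
\end{cor}

The family $y^2=x(x+a)(x+b)$ was treated by Helfgott \cite{Hel}. For general
$B$ we need the usual hypothesis of the squarefree sieve:
\begin{enumerate}
\item[(S)] the upper density of
$\{v\in\Z^n : p^2\mid B(v)\text{ for some }p>P\}$ tends to $0$ as $P\to\infty$.
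\end{enumerate}

\begin{theorem}\label{t.czero}
Assume \textup{(S)} and $\fc=0$. The latter holds for every family over an
open subscheme of $\A^1$ or of $\PP^1$, and whenever all the $Q_i$ vanish.
\begin{enumerate}
\item If $M\ne1$, then $W$ has strong mean zero if and only if $\lambda(M)$
does.
\item If $M=1$, then the conclusion of Theorem \ref{t.linear} (2) holds.
\end{enumerate}
\end{theorem}

That $\lambda(M)$ has strong mean zero is a form of Chowla's conjecture. Thus
Theorem \ref{t.czero} carries the main theorems of \cite{Hel} from elliptic
curves to all one-parameter symplectic families. For binary forms, (S) is
known if the $F_i$ have degree $\le6$ \cite{Gre} and follows from the $abc$
conjecture in general \cite{Gra}. Chowla's conjecture is known for binary
forms of degree $\le3$ (see \cite[Section 2.2]{Hel}) and for products of
linear forms \cite{GT1,GT2,GTZ}. Theorem \ref{t.czero} also applies
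unconditionally to the curves $y^k=F(x,z)$ with $k$ odd and $F$ an arbitrary
binary form of degree divisible by $k$ (Corollary \ref{c.cyclic}).

When $\fc\ne0$, known results on the Liouville function do not suffice for
Theorem \ref{t.linear}. We obtain the cancellation from one Jacobi symbol and
treat all the other factors as arbitrary.

\begin{theorem}\label{t.jacobi}
Let $x,y\colon\Z^n\to\Z$ be linearly independent linear forms, and let
$e_1,\dots,e_t\in\Z^n$ satisfy $x(e_j)\ne0$. For every bounded box $\Omega$ and
every class $a$ modulo $q$, we have
\[\sum_{v\in X\Omega,\ v\equiv a\ (\mathrm{mod}\ q)}
\jac{x(v)}{y(v)}\prod_{j=1}^tf_j(v)=o(X^n),\]
uniformly in the functions $f_j\colon\Z^n\to[-1,1]$ such that
$f_j(v+e_j)=f_j(v)$.
\end{theorem}

The Cauchy--Schwarz inequality alone leads here to character sums whose
modulus is a large power of their length. We avoid such sums by first using
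multiplicativity in $y$, as in the method of Daboussi and K\'atai \cite{Kat},
which Frantzikinakis and Host \cite{FH} brought to bear on Gowers norms. This
moves the directions $e_j$ in many ways, and the concatenation theorem of Tao
and Ziegler \cite{TZ} then reduces the problem to Weil's bound.

If $\fc\ne0$ and $M$ or $\fc$ is not linear, we do not determine the mean. In
that case, which includes the family of all elliptic curves, our results only
reduce the question, under (S), to Chowla's conjecture twisted by the Jacobi
symbols of Theorem \ref{t.shape}.

\paragraph*{Organization}
In Section \ref{s.local}, we define $Q_i$ and $\chi_i$ and compute the local
root numbers near the boundary. In Section \ref{s.rec}, we prove Theorem
\ref{t.shape}. In Section \ref{s.jacobi}, which can be read independently, we
prove Theorem \ref{t.jacobi}. In Section \ref{s.mean}, we prove Theorems
\ref{t.linear} and \ref{t.czero} and discuss examples.

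\section{Root numbers along the boundary}\label{s.local}
The goal of this section is Proposition \ref{p.boundary}, which computes
$w_p(v)$ when $p$ divides $B(v)$ exactly once.

\subsection{Symplectic families}
We fix a prime $\ell$ and an embedding of $\Q_\ell$ in $\mathbb{C}$. A lisse
$\Q_\ell$-sheaf or an $\ell$-adic Galois representation is called
\emph{symplectic} if it is equipped with a perfect alternating pairing with
values in $\Q_\ell(1)$.

Let $p\ne\ell$ and let $V$ be a symplectic representation of
$\Gal(\overline\Q_p/\Q_p)$, with Weil--Deligne representation $(\rho,N)$. Let
$I$ be the inertia group and $\Phi$ a geometric Frobenius element. The twist
$\rho_0=\rho\otimes\lvert\,\cdot\,\rvert^{-1/2}$ preserves a nondegenerate
alternating form, and the root number of $V$ is
\begin{equation}\label{e.root}
w(V)=\varepsilon(\rho_0)\,
\det\bigl(-\Phi\mid V^{\rho(I)}/(\Ker N)^{\rho(I)}\bigr)\in\{\pm1\}.
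\end{equation}
Here $\varepsilon$ is the local constant in the normalization of Langlands
\cite[(3.6), (4.1.6)]{Tat}. We take the additive character $\psi$ of $\Q_p$ to
have kernel $\Z_p$, and use $\psi\circ\mathrm{Tr}$ over extensions.

\begin{definition}\label{d.family}
A \emph{symplectic family} on $U$ consists of a symplectic sheaf $\cV$ on $U$
and locally constant functions $w_\ell\colon U(\Q_\ell)\to\{\pm1\}$ and
$w_\infty\colon U(\R)\to\{\pm1\}$, subject to the following conditions.
\begin{enumerate}
\item $\cV$ extends to a lisse sheaf on the complement of $B=0$ in
$\A^n_{\Z[1/m]}$, for some $m\ge1$.
\item The local monodromy of $\cV$ along each $D_i$ is quasi-unipotent, and
its characteristic polynomial has integer coefficients.
\end{enumerate}
For $p\ne\ell$ and $v\in U(\Q_p)$ we put $w_p(v)=w(\cV_v)$. For $v\in U(\Q)$ we
put $W(v)=w_\infty(v)\prod_pw_p(v)$.
\end{definition}

By (1), almost all factors of the product are $1$. By a theorem of Kisin
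\cite[Theorem 5.1]{Kis}, for $p\ne\ell$ the isomorphism class of the Galois
representation $\cV_v$ is locally constant in $v\in U(\Q_p)$. Hence every $w_p$
is locally constant.

\begin{example}\label{ex.geom}
Let $f\colon\mathcal{X}\to U$ be smooth and projective, and let
$\cV=R^{2j-1}f_*\Q_\ell(j)$. Hard Lefschetz and Poincar\'e duality make $\cV$
symplectic. Condition (1) follows by spreading out, and (2) follows from the
monodromy theorem and comparison with singular cohomology. We define $w_\ell$
by \eqref{e.root} using $\ell'$-adic cohomology for a second prime $\ell'$. The
sign $w_\infty$ is determined by the Hodge numbers and is constant. The same
construction applies to polarized motivic subquotients. For abelian schemes,
$W$ is the usual root number. In general $W$ is conjecturally independent of
$\ell$ and $\ell'$, and our results hold for every choice.
\end{example}

\begin{construction}\label{c.inv}
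Let $K$ be a Henselian discretely valued field of residue characteristic
different from $\ell$, and let $V$ be a tamely ramified symplectic
representation of its Galois group. Assume that a generator $T$ of tame
inertia acts quasi-unipotently, with characteristic polynomial
$(u-1)^a\phi(u)\in\Z[u]$, where $\phi(1)\ne0$. The roots of $\phi$ can be grouped
into pairs $\{\zeta,\zeta^{-1}\}$. We put
\[\delta(V)=(-1)^{\deg(\phi)/2}\phi(1)=\prod_{\{\zeta,\zeta^{-1}\}}(\zeta+\zeta^{-1}-2)\in\Z-\{0\}.\]
Let $V^u$ be the generalized eigenspace of $T$ for the eigenvalue $1$, let
$N\colon V^u\to V^u(-1)$ be the logarithm of monodromy, and put
\[Q(V)=V^u/\Ker N.\]
The form $\langle x,Ny\rangle$ on $Q(V)$ is symmetric, nondegenerate, and
Galois invariant. Thus $\det Q(V)$ has order at most two. It is unramified,
since inertia acts unipotently on $Q(V)$.

Given a symplectic family, we apply this to the representation $V_i$ defined
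by $\cV$ over the Henselization of $\A^n_\Q$ at the generic point of $D_i$. We
put $Q_i=Q(V_i)$, regard $\det Q_i$ as a square class by Kummer theory, and put
\[\chi_i=\delta(V_i)\cdot\det Q_i\in\Q(D_i)^\times/\Q(D_i)^{\times2}.\]
This defines $M$ and $\fc$ by \eqref{e.inv}.
\end{construction}

\subsection{The tame formula}
For abelian varieties, the following lemma is a reformulation of Bisatt's
formula \cite{Bis}. We give a proof that applies to all symplectic
representations.

\begin{lemma}\label{l.tame}
Let $p\ne2,\ell$, and let $V$ be as in Construction \ref{c.inv}, with
$K=\Q_p$. Then
\[w(V)=(-1)^{\dim Q(V)}\det(\Phi\mid Q(V))\leg{\delta(V)}{p}.\]
\end{lemma}

\begin{proof}
We have $V^{\rho(I)}=V^u$. By \eqref{e.root}, we must show that
$\varepsilon(\rho_0)=(\delta(V)/p)$. Choose a prime above $p$ and use it to
identify the roots of unity of order prime to $p$ with
$\overline\F_p^\times$. For any tame representation $\sigma$ of the Weil group
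preserving a nondegenerate alternating form, the product
$\delta(\sigma)=\prod(\zeta+\zeta^{-1}-2)$ over the pairs of eigenvalues
$\zeta\ne1$ of $T$ lies in $\F_p^\times$, because the eigenvalues are permuted
by $\zeta\mapsto\zeta^p$. We show that $\varepsilon(\sigma)=(\delta(\sigma)/p)$
for every such $\sigma$. Both sides are multiplicative and depend only on the
semisimplification. We may therefore assume that $\sigma=\tau\oplus\tau^\vee$
or $\sigma=\tau$, with $\tau$ irreducible.

The representation $\tau$ is induced from a tame character $\theta$ of
$E^\times$, where $E/\Q_p$ is unramified of degree $f$ and the conjugates of
$\theta$ are distinct. Let $g\in\F_{p^f}^\times$ be the generator that
corresponds to $T$ by class field theory, and put $\zeta=\theta(g)$. The
eigenvalues of $T$ on $\tau$ are the $\zeta^{p^j}$, $0\le j<f$.

Assume $\sigma=\tau\oplus\tau^\vee$. Then
$\varepsilon(\sigma)=\det\tau(-1)=\theta(-1)=\zeta^{(p^f-1)/2}$. If $\zeta=1$,
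both sides are $1$. Otherwise $\delta(\sigma)$ is the norm from $\F_{p^f}$ to
$\F_p$ of $(\zeta-1)^2/\zeta$, and its Legendre symbol is $\zeta^{(p^f-1)/2}$.

Assume $\sigma=\tau$. Since $\tau$ is self-dual and not orthogonal,
$\theta^{-1}$ is the conjugate of $\theta$ under an automorphism of $E$ of order
two. Let $E_0$ be its fixed field and let $q=p^{f/2}$. The character $\theta$
is trivial on the norms from $E$ to $E_0$. It is nontrivial on $E_0^\times$,
since otherwise $\tau$ would be orthogonal. Hence $\theta=\theta_0\eta$, where
$\eta$ is the unramified quadratic character of $E^\times$ and $\theta_0$ is
trivial on $E_0^\times$ and has conductor exponent one. Let $\xi$ be the
Teichm\"uller lift of $g^{(q+1)/2}$, so that $E=E_0(\xi)$ and $\xi^2\in E_0$. By
Fr\"ohlich and Queyrut \cite[Theorem 3]{FQ},
$\varepsilon(\theta_0)=\theta_0(\xi)$. As $E/\Q_p$ is unramified, we get
\[\varepsilon(\tau)=\varepsilon(\theta)=\eta(p)\,\varepsilon(\theta_0)=-\zeta^{(q+1)/2}.\]
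Choose $z\in\overline\F_p$ with $z^2=\zeta$. Then $\delta(\tau)$ is the norm from
$\F_q$ to $\F_p$ of $(z-z^{-1})^2$, so its Legendre symbol is
$(z-z^{-1})^{q-1}$. Since $z^{q+1}=\zeta^{(q+1)/2}=\pm1$, this equals
$-\zeta^{(q+1)/2}$.
\end{proof}

\subsection{Specialization}
A closed subscheme $Y\subseteq\A^n_\Z$ is called \emph{small} if $Y_\Q$ has
codimension at least two in $\A^n_\Q$. For $v\in\Z_p^n$ we write $\bar v$ for its
reduction modulo $p$. Choose $g_i\in\Z[v_1,\dots,v_n]$, not divisible by $F_i$,
whose restriction to $D_i$ represents $\chi_i$.

\begin{prop}\label{p.boundary}\leavevmode
\begin{enumerate}
\item The cycle $\fc$ is supported in the singular locus of $B=0$.
\item There exist a finite set $\Sigma$ of primes and a small subscheme $Y$ of
$B=0$ with the following property. Let $p\notin\Sigma$ and $v\in\Z_p^n$ with
$\bar v\notin Y$. If $p\nmid B(v)$, then $w_p(v)=1$. If $\ord_pF_i(v)=1$, then
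\[w_p(v)=(-1)^{\dim Q_i}\leg{g_i(v)}{p}.\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Sigma$ be the set of prime divisors of $2\ell m\prod_i\delta(V_i)$. Let $y$
be a point of $\A^n_{\Z[1/\Sigma]}$ at which $F_i$ vanishes and the hypersurface
$B=0$ is smooth over $\Z$. Let $\mathcal{O}$ be the Henselian local ring of
$\A^n_\Z$ at $y$. The generic point of $\mathcal{O}/F_i$ has characteristic
zero, so every finite \'etale cover of $\mathcal{O}[1/F_i]$ is tamely ramified
along $F_i$. By Abhyankar's lemma \cite[XIII 5.2, 5.3]{SGA1}, the fundamental
group $\pi$ of $\mathcal{O}[1/F_i]$ fits into an exact sequence
\[1\to\prod_{l\ne\mathrm{char}\,k(y)}\Z_l(1)\to\pi\to\Gal(\overline{k(y)}/k(y))\to1,\]
where the kernel acts through the roots of $F_i$. The inertia group at the
generic point of $\mathcal{O}/F_i$ surjects onto this kernel. Consequently $Q_i$
is the restriction of a representation of $\pi$, defined by the same formula.
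Its determinant is a quadratic character of
$\pi_1(\mathcal{O})=\pi_1(\mathcal{O}/F_i)$. Thus, in the fraction field of
$\mathcal{O}/F_i$, the square class $\det Q_i$ is represented by a unit $u$ of
$\mathcal{O}/F_i$. Taking for $y$ a point of codimension two of $\A^n_\Q$, we
obtain (1).

For (2), let $Y$ be the union of the non-smooth locus of $B=0$ and the
subschemes $F_i=g_i=0$. If $p\nmid B(v)$, then $\cV_v$ is unramified and
$w_p(v)=1$. If $\ord_pF_i(v)=1$, take $y=\bar v$. The homomorphism
$\mathcal{O}\to\Z_p$ given by $v$ carries $F_i$ to a uniformizer. It therefore
identifies the tame Galois group of $\Q_p$ with $\pi$. It follows that
\[\delta(\cV_v)=\delta(V_i),\qquad\dim Q(\cV_v)=\dim Q_i,\qquad
\det(\Phi\mid Q(\cV_v))=\leg{u(y)}{p}.\]
The unit $\delta(V_i)ug_i$ is a square in the fraction field of the normal ring
$\mathcal{O}/F_i$, hence in that ring. We conclude by Lemma \ref{l.tame}.
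\end{proof}

\begin{lemma}\label{l.czero}
We have $\fc=0$ in each of the following cases: $n=1$; the family is pulled
back from an open subscheme of $\PP^1$; all the $Q_i$ vanish.
\end{lemma}

\begin{proof}
In the first case there are no points of codimension two. In the second case,
$\chi_i$ comes from the residue field of a closed point of $\PP^1_\Q$, because
$\A^2-\{0\}\to\PP^1$ is smooth. In the third case, $\chi_i=\delta(V_i)$. In both of
these cases $\chi_i$ is represented by a function that is algebraic over $\Q$,
and such a function has divisor zero.
\end{proof}

\section{Reciprocity}\label{s.rec}
In this section we prove Theorem \ref{t.shape}. For a prime $p$ and
$x\in\Z_p$, let $\kappa_p(x)$ be the Legendre symbol $(x/p)$ if $p\nmid2x$, and
$1$ otherwise. For integers $x$ and $y\ne0$ we put
\begin{equation}\label{e.jacobi}
\jac{x}{y}=\prod_p\kappa_p(x)^{\ord_py},\qquad\jac{x}{0}=0.
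\end{equation}
This symbol is completely multiplicative in $y$, and has period $\lvert y\rvert$
in $x$.

\begin{definition}\label{d.euler}
A function $h$ is \emph{Eulerian} (relative to $B$) if there exist a nonzero
multiple $R$ of $B$ in $\Z[v_1,\dots,v_n]$ and a factorization
$h(v)=h_\infty(v)\prod_ph_p(v)$, valid for $v\in\Z^n$ with $R(v)\ne0$, such that:
\begin{enumerate}
\item $h_\infty\colon\R^n-\{R=0\}\to\{\pm1\}$ is semi-algebraic;
\item each $h_p\colon\Z_p^n-\{R=0\}\to\{\pm1\}$ is locally constant;
\item for some finite set $\Sigma$ of primes and some small subscheme $Y$ of
$R=0$, we have $h_p(v)=1$ whenever $p\notin\Sigma$, $\bar v\notin Y$, and
$p^2\nmid B(v)$.
\end{enumerate}
\end{definition}

We use the Gersten complex for Milnor $K$-theory modulo $2$:
\begin{equation}\label{e.gersten}
K_2(\Q(v_1,\dots,v_n))/2\xrightarrow{\ \partial\ }
\bigoplus_D\Q(D)^\times/\Q(D)^{\times2}\xrightarrow{\ \dv\ }Z^2(\A^n_\Q)/2.
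\end{equation}
Here $D$ runs through the prime divisors of $\A^n_\Q$, and $\partial$ is given by
tame symbols. By homotopy invariance \cite[Proposition 8.6]{Ros}, the complex
is exact in the middle. Let $\chi$ be the element of the middle group with
component $\chi_i$ at $D_i$ and trivial components elsewhere. Then
$\dv\chi=\fc$. In particular, the pairs $(g_i,F_i)$ satisfy the hypothesis of
Theorem \ref{t.shape}.

\begin{proof}[Proof of Theorem \ref{t.shape}]
Let $\gamma$ be the element of the middle group of \eqref{e.gersten} with
components $\gamma_D=\prod_kG_k^{\ord_DH_k}|_D$. Then $\dv\gamma$ is the sum of the
intersection cycles, so that $\dv(\chi\gamma)=0$. Hence there exist finitely many
nonzero $a_j,b_j\in\Z[v_1,\dots,v_n]$ such that
\begin{equation}\label{e.residue}
\partial\alpha=\chi\gamma,\qquad\alpha=\sum_j\{a_j,b_j\}.
\end{equation}
Let $R=B\prod_kG_kH_k\prod_ja_jb_j$. For every place $p\le\infty$, let
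$\alpha_p(v)$ be the product of the Hilbert symbols $(a_j(v),b_j(v))_p$. Put
$h_\infty=w_\infty\alpha_\infty$ and
\begin{equation}\label{e.hp}
h_p(v)=w_p(v)\,(-1)^{\ord_pM(v)}\,\alpha_p(v)\prod_k\kappa_p(G_k(v))^{\ord_pH_k(v)}.
\end{equation}
By Hilbert reciprocity, $h=h_\infty\prod_ph_p$ satisfies the identity of the
theorem. Conditions (1) and (2) of Definition \ref{d.euler} hold, since $U(\R)$
has finitely many components, all semi-algebraic, and each $w_p$ is locally
constant.

It remains to check (3). We start with $\Sigma$ and $Y$ as in Proposition
\ref{p.boundary}. We add to $\Sigma$ the primes dividing the content of $R$, and
to $Y$ the common zeros of any two distinct nonconstant irreducible factors of
$R$. Let $p\notin\Sigma$, $\bar v\notin Y$, and $p^2\nmid B(v)$. If $p\nmid R(v)$,
all factors of \eqref{e.hp} are $1$. Otherwise exactly one irreducible factor
$F$ of $R$ vanishes at $\bar v$. Let $D$ be its divisor and let $e=\ord_pF(v)$.
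If $a_j=F^\mu a'$ and $b_j=F^\nu b'$ with $a',b'$ prime to $F$, then
\[(a_j(v),b_j(v))_p=\leg{(-1)^{\mu\nu}a'(v)^\nu b'(v)^\mu}{p}^e.\]
The numerator is the value at $v$ of a polynomial representing the tame symbol
of $\{a_j,b_j\}$ along $D$. Since $G_k$ and $H_k$ are coprime, the last product in
\eqref{e.hp} is $(\gamma_D(\bar v)/p)^e$. After enlarging $\Sigma$ and $Y$ again,
the identity of square classes \eqref{e.residue} along each of these finitely
many $D$ can be evaluated at $\bar v$. We obtain
\[h_p(v)=w_p(v)\,(-1)^{\ord_pM(v)}\leg{\chi_D(\bar v)}{p}^e,\]
where $\chi_D=g_i$ if $D=D_i$, and $\chi_D=1$ if $F\nmid B$. If $F\nmid B$, the three
factors are $1$. If $D=D_i$, then $e=1$ and $\ord_pM(v)\equiv\dim Q_i$ modulo $2$,
so that $h_p(v)=1$ by Proposition \ref{p.boundary}.
\end{proof}

\section{Uniformity of the Jacobi symbol}\label{s.jacobi}
After recalling some facts about box norms, we prove Theorem \ref{t.jacobi}.
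We write $\E$ for an average over a finite set or multiset.

\subsection{Box norms}
Let $g$ be a real function on a product of $d$ nonempty finite sets. Let
$b_1,\dots,b_d$ be functions on the same product, bounded by $1$, with $b_j$
independent of the $j$-th variable. Applying the Cauchy--Schwarz inequality
$d$ times gives \cite[Appendix B]{GT1}
\begin{equation}\label{e.box}
\Bigl\lvert\E_h\,g(h)\prod_jb_j(h)\Bigr\rvert^{2^d}\le
\E_{h^0,h^1}\prod_{\omega\in\{0,1\}^d}g(h_1^{\omega_1},\dots,h_d^{\omega_d}).
\end{equation}

Let $\Gamma$ be a finite quotient of $\Z^2$, let $f\colon\Gamma\to[-1,1]$, and let
$A_1,\dots,A_d$ be nonempty finite multisets in $\Z^2$. The box norm of $f$ is
defined by
\[\lVert f\rVert_{A_1,\dots,A_d}^{2^d}=\E_{u\in\Gamma}\,\E_{h_j^0,h_j^1\in A_j}
\prod_{\omega\in\{0,1\}^d}f(u+h_1^{\omega_1}+\dots+h_d^{\omega_d}).\]
It lies in $[0,1]$ and is symmetric in the $A_j$. Sums of multisets are taken
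with multiplicity. The right-hand side is an average of expressions
$\E_u\lvert\E_{h\in A_1}g(u+h)\rvert^2$, and averaging over translates is a
contraction of $L^2(\Gamma)$. Hence
\begin{equation}\label{e.monotone}
\lVert f\rVert_{A+A_1,A_2,\dots,A_d}\le\lVert f\rVert_{A_1,A_2,\dots,A_d}
\end{equation}
for every nonempty finite multiset $A$.

A \emph{progression} is a multiset $A=\{hu:\lvert h\rvert\le L\}$, where
$u\in\Z^2$, $L>0$, and $h$ runs through integers. We write
$\epsilon A=\{hu:\lvert h\rvert\le\epsilon L\}$. The following is a special case
of the Bessel inequality for box norms \cite[Theorem 1.24]{TZ}.

\begin{theorem}[Tao--Ziegler]\label{t.TZ}
For every $d\ge1$ and $\delta>0$ there exists $\epsilon\in(0,1]$, depending only on
$d$ and $\delta$, with the following property. Let $\Gamma$ and $f$ be as above,
let $I$ be a nonempty finite set, and let $A_{p,j}$ ($p\in I$, $1\le j\le d$) be
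progressions. If $\lVert f\rVert_{A_{p,1},\dots,A_{p,d}}\ge\delta$ for all $p\in I$,
then
\[\E_{p,p'\in I}\,\lVert f\rVert_{(\epsilon A_{p,i}+\epsilon A_{p',j})_{1\le i,j\le d}}>\epsilon.\]
\end{theorem}

We will combine this with the uniformity of $[x/y]$ in the variable $x$.

\begin{lemma}\label{l.weil}
Let $s\ge2$, $D\ge1$, $x$, and $y$ be integers with $0<\lvert y\rvert\le X$, and let
$0<\eta\le1$. Let $r\nmid2D$ be a prime with $\ord_ry=1$. Let
$b_1,\dots,b_s\colon\Z^s\to[-1,1]$, with $b_j$ independent of $h_j$. Then
\[\Bigl\lvert\E_{\lvert h_1\rvert,\dots,\lvert h_s\rvert\le\eta X}
\jac{x+D(h_1+\dots+h_s)}{y}\prod_jb_j(h)\Bigr\rvert\ll_s\eta^{-s}r^{-1/2^{s+1}}.\]
\end{lemma}

\begin{proof}
Enlarge the range of each $h_j$ to an interval whose cardinality is a multiple
of $\lvert y\rvert$ and at most $4X$. As $s\ge2$, the indicator functions of the
original ranges can be absorbed into the $b_j$. This costs a factor of at most
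$(4/\eta)^s$. By \eqref{e.box}, the $2^s$-th power of the new average is at most
\[\E_{h^0,h^1\in(\Z/y)^s}\prod_\omega\jac{x+D\sum_jh_j^{\omega_j}}{y}.\]
By the Chinese remainder theorem, this is a product over the primes dividing
$y$ of averages of absolute value at most $1$. The factor at $r$ is
\[\E_{u\in\F_r,\ k\in\F_r^s}\prod_\omega\kappa_r(u+\omega\cdot k).\]
For all but a proportion $O_s(1/r)$ of the $k$, the $2^s$ shifts $\omega\cdot k$ are
distinct. For these $k$, Weil's bound shows that the average over $u$ is
$O_s(r^{-1/2})$.
\end{proof}

\subsection{Proof of Theorem \ref{t.jacobi}}
We first normalize the sum. Complete $x,y$ to a system $(x,y,z)$ of $n$
independent integral linear forms, where $z=(z_1,\dots,z_{n-2})$. This
identifies $\Z^n$ with a sublattice of finite index in $\Z^n$, off which we
extend the $f_j$ by zero. The class $a$ modulo $q$ becomes a periodic set, whose
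indicator function is invariant under a nonzero multiple of $(1,0,0)$. Up to a
set of arbitrarily small volume, the image of $\Omega$ is a finite disjoint
union of boxes in the coordinates $(x+y,y,z)$. The indicator function of such a
box is the product of a function invariant under $(1,-1,0)$ and a function
invariant under $(1,0,0)$. We include these indicator functions among the
$f_j$ and rescale $X$. It then suffices to prove
\[S=\sum_{(x,y,z)\in\Z^n}\jac{x}{y}F(x,y,z)=o(X^n),\]
where $F=\prod_{j=1}^tf_j$ is supported in $[-X,X]^n$, $t\ge2$, and $X$ is an
integer. Write $e_j=(a_j,b_j,c_j)$, so that $a_j\ne0$.

Assume on the contrary that $\lvert S\rvert\ge\delta(2X+1)^n$ for some $\delta>0$,
some sequence $X\to\infty$, and some functions $f_j$ depending on $X$.

\emph{Step 1: the sum remains large on the multiples of many primes.} Put
\[\beta(y)=(2X+1)^{1-n}\sum_{x,z}\jac{x}{y}F(x,y,z),\]
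so that $\lvert\beta\rvert\le1$. Passing to a subsequence, we may assume that
$\E_{\lvert y\rvert\le X}\beta(y)$ has a limit $\beta_0$, and that
$\E_{\lvert y\rvert\le X}\beta(y)\,p\one_{p\mid y}$ has a limit $\beta_p$ for every
prime $p$. Then $\lvert\beta_0\rvert\ge\delta$. The functions
$(p\one_{p\mid y}-1)/\sqrt{p-1}$ are asymptotically orthonormal, so Bessel's
inequality gives
\[\sum_p\frac{(\beta_p-\beta_0)^2}{p-1}\le1.\]
Call $p$ \emph{good} if $\lvert\beta_p\rvert>\delta/2$. The sum of the reciprocals of
the good primes diverges. Hence for every $k$ there are arbitrarily large $P$
such that $[P,2P)$ contains a set $I$ of $k$ good primes. We take
$P>\max_{i,j}\lvert a_ib_j\rvert$, and will choose $k$ in Step 3. Both $I$ and $P$
stay fixed as $X\to\infty$. For $p\in I$ and large $X$, multiplicativity gives
\begin{equation}\label{e.large}
\Bigl\lvert\sum_{x,y,z}\jac{x}{y}\kappa_p(x)F(x,py,z)\Bigr\rvert
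\ge\frac{\delta(2X+1)^n}{2p}\ge\frac{\delta X^n}{P}.
\end{equation}

\emph{Step 2: each good prime gives a large box norm.} Put
\[J(x,y)=\jac{x}{y}\one_{\lvert x\rvert\le X}\one_{\lvert y\rvert\le X/P},\qquad
A_{p,j}=\{h(pa_j,b_j):\lvert h\rvert\le X/P\}.\]
We also regard $J$ as a function on
$\Gamma=\Z/\lceil CX\rceil\times\Z/\lceil CX/P\rceil$, where $C$ is a large constant
depending only on the $e_j$. In this step, implied constants depend only on
$n$ and the $e_j$.

In \eqref{e.large} we may replace $[x/y]$ by $J(x,y)$. The function $f_j(x,py,z)$
is invariant under $e_{p,j}=(pa_j,b_j,pc_j)$. The function $\kappa_p(x)$ is invariant
under $e_{p,1}$, and we absorb it into the first factor. Translate the
summation variable $v=(x,y,z)$ by $\sum_jh_je_{p,j}$ and average over
$\lvert h_j\rvert\le X/P$. The summand then vanishes unless $x,z=O(X)$ and
$y=O(X/P)$, and its $j$-th factor does not depend on $h_j$. By \eqref{e.box}, for
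fixed $v$ the average over $h$ has absolute value at most $\rho(x,y)^{1/2^t}$,
where
\[\rho(u)=\E_{h_j^0,h_j^1\in A_{p,j}}\prod_\omega
J(u+h_1^{\omega_1}+\dots+h_t^{\omega_t})\ge0\qquad(u\in\Z^2).\]
For $C$ large there is no wrapping around in $\Gamma$, so that
$\sum_{u\in\Z^2}\rho(u)=\lvert\Gamma\rvert\,\lVert J\rVert^{2^t}_{A_{p,1},\dots,A_{p,t}}$.
By H\"older's inequality, the left-hand side of \eqref{e.large} is
$O(X^nP^{-1}\lVert J\rVert_{A_{p,1},\dots,A_{p,t}})$. Therefore
\[\lVert J\rVert_{A_{p,1},\dots,A_{p,t}}\ge\delta_1\qquad(p\in I),\]
where $\delta_1>0$ does not depend on $k$, $P$, or $X$.

\emph{Step 3: concatenation.} Let $\epsilon$ be given by Theorem \ref{t.TZ} for $t$
and $\delta_1$, and choose $k>2/\epsilon$. The pairs with $p=p'$ contribute at most
$1/k$ to the average in that theorem. Passing to a further subsequence, we find
distinct primes $p,p'\in I$ such that, for all $X$ in the sequence,
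\begin{equation}\label{e.concat}
\lVert J\rVert_{(R_{ij})_{1\le i,j\le t}}>\epsilon/2,\qquad
R_{ij}=\epsilon A_{p,i}+\epsilon A_{p',j}.
\end{equation}

\emph{Step 4: the norm in \eqref{e.concat} tends to zero.} From now on, implied
constants may depend on all the data fixed so far, but not on $X$ or on the
parameters $\eta$ and $r_0$ introduced below.

The group generated by $(pa_i,b_i)$ and $(p'a_j,b_j)$ contains a nonzero
horizontal vector. If $b_i=0$, the first generator is one. If $b_i\ne0$, we take
$(pa_ib_j-p'a_jb_i,0)$, which is nonzero because $p\nmid p'a_jb_i$. Hence there is
$D\ge1$ such that $(D,0)$ belongs to all of these $s=t^2$ groups. For
$0<\eta\le1$, put
\[H=\{(Dh,0):\lvert h\rvert\le\eta X\}.\]
Translating $R_{ij}$ by an element of $H$ shifts its two parameters by
$O(\eta X)$. Thus the probability measures defined by $R_{ij}$ and $R_{ij}+H$
differ by $O(\eta)$ in total variation. By \eqref{e.monotone},
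\[\lVert J\rVert^{2^s}_{(R_{ij})}\le\lVert J\rVert^{2^s}_{(R_{ij}+H)}+O(\eta)
\le\lVert J\rVert^{2^s}_{H,\dots,H}+O(\eta).\]
In the last norm, $y$ is the same at all $2^s$ vertices. The cutoff
$\one_{\lvert x\rvert\le X}$ also takes the same value at all vertices, except for a
proportion $O(\eta)$ of the base points. Hence
\[\lVert J\rVert^{2^s}_{H,\dots,H}\le O(\eta)+\E_{0<\lvert y\rvert\le X/P}\max_x
\Bigl\lvert\E_{\lvert h_j^0\rvert,\lvert h_j^1\rvert\le\eta X}\prod_\omega
\jac{x+D\sum_jh_j^{\omega_j}}{y}\Bigr\rvert.\]
Fix $h^0$. Every factor with $\omega\ne(1,\dots,1)$ is independent of at least one
of the variables $h_j^1$. So Lemma \ref{l.weil} bounds the inner average by
$O(\eta^{-s}r_0^{-1/2^{s+1}})$, provided that $\ord_ry=1$ for some prime $r>r_0$,
where $r_0>2D$. The integers $y$ with no such prime have density zero, because
$\prod_{r>r_0}(1-r^{-1}+r^{-2})=0$. We conclude that
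\[\limsup_{X\to\infty}\,\lVert J\rVert^{2^s}_{(R_{ij})}\ll\eta+\eta^{-s}r_0^{-1/2^{s+1}}.\]
Letting $r_0\to\infty$ and then $\eta\to0$ contradicts \eqref{e.concat}.\qed

\section{Average root numbers}\label{s.mean}
In this section we show that Eulerian factors do not affect cancellation, and
we deduce the remaining results of the introduction.

\subsection{Eulerian functions}
Let $h$ be Eulerian. The function $h_\infty$ is determined by the signs of
finitely many nonzero polynomials. Away from the zeros of their leading forms,
$h_\infty(Xu)$ therefore converges locally uniformly as $X\to\infty$ to a locally
constant function $h^*_\infty(u)$. The following lemma is a standard sieve
argument, of the kind used in \cite{Hel}.

\begin{lemma}\label{l.euler}
Assume \textup{(S)}, and let $h$ be Eulerian.
\begin{enumerate}
\item A bounded function $\varphi$ has strong mean zero if and only if
$h\varphi$ does.
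\item The mean of $h$ exists and equals the absolutely convergent product
\begin{equation}\label{e.mean}
2^{-n}\int_{[-1,1]^n}h^*_\infty(u)\,du\ \prod_p\int_{\Z_p^n}h_p(v)\,dv.
\end{equation}
\item The function $h$ does not have strong mean zero.
\end{enumerate}
\end{lemma}

\begin{proof}
A small subscheme has $O(p^{n-2})$ points over $\F_p$ for large $p$. We apply
this to $Y$ and to the non-smooth locus of $B=0$. Together with Hensel's lemma
at the smooth points, it shows that $h_p=1$ outside a set of measure
$O(p^{-2})$. Thus $\int h_p=1+O(p^{-2})$.

By Ekedahl's sieve \cite{Eke}, the set of $v\in\Z^n$ that reduce into $Y$ modulo
some prime $p>P$ has upper density tending to zero as $P\to\infty$. With (S),
this shows that $h=h_\infty\prod_{p\le P}h_p$ outside a set whose upper density
tends to zero. For each $p\le P$, the zero set of $R$ in $\Z_p^n$ is closed and of
measure zero. Hence, for large $k$, the function $h_p$ is constant on all but a
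small proportion of the classes modulo $p^k$. It follows that, on $X\Omega$, we
can approximate $h$ in mean, as closely as we wish, by a fixed finite linear
combination of functions
$\one_{\Omega'}(v/X)\one_{v\equiv a'\ (\mathrm{mod}\ q')}$. Since $h^2=1$, this proves
(1). By the Chinese remainder theorem, the same approximation gives
\[\lim_{X\to\infty}X^{-n}\sum_{v\in X\Omega,\ v\equiv a\ (\mathrm{mod}\ q)}h(v)
=\int_\Omega h^*_\infty\ \prod_p\int_{a+q\Z_p^n}h_p,\]
and (2) follows.

For (3), choose $P$ such that $\int h_p>0$ for all $p>P$. Choose a class $a$ modulo
$q$, where $q$ has only prime factors $\le P$, such that $h_p$ is constant on
$a+q\Z_p^n$ for every $p\le P$. Choose a box $\Omega$ of positive volume on which
$h_\infty^*$ is constant. The limit above is then nonzero.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{t.czero}]
The cases in which $\fc=0$ are those of Lemma \ref{l.czero}. Theorem
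\ref{t.shape} with $s=0$ gives $W=h\lambda(M)$, and we apply Lemma \ref{l.euler}.
When $M=1$, the local factors in \eqref{e.mean} are $h_p=w_p\alpha_p$, where
$\partial\alpha=\chi$.
\end{proof}

\begin{prop}\label{p.cnonzero}
Assume \textup{(S)}. Assume that $M$ is a product, possibly empty, of
polynomials of degree one, and that $\fc$ is a nonzero sum of linear subspaces
defined over $\Q$. Then $W$ has strong mean zero.
\end{prop}

\begin{proof}
Write $\fc=Z_1+\dots+Z_s$ with the $Z_k$ distinct. Choose integral linear forms
$x_k,y_k$ defining $Z_k$. The forms vanishing on $Z_1$ make up a space of
dimension two. By avoiding finitely many lines in it, we may choose $x_1$ so
that it does not vanish identically on any $Z_k$ with $k\ge2$, and is not
proportional to the linear part of any factor $L$ of $M$. By Theorem
\ref{t.shape} and Lemma \ref{l.euler} (1), it suffices to show that
\[\jac{x_1(v)}{y_1(v)}\prod_{k\ge2}\jac{x_k(v)}{y_k(v)}\prod_{L\mid M}\lambda(L(v))\]
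has strong mean zero. The factor indexed by $k\ge2$ is invariant under
$Z_k\cap\Z^n$, and $\lambda(L)$ is invariant under the kernel of the linear part of
$L$. Each of these groups contains a vector $e$ with $x_1(e)\ne0$. We conclude by
Theorem \ref{t.jacobi}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.linear}]
Hypothesis (S) holds. Indeed, the number of $v\in[-X,X]^n$ such that $F_i(v)$ is
a nonzero multiple of $p^2$ is $O(X^n/p^2)$, and the primes dividing two of the
$F_i(v)$ are handled by Ekedahl's sieve.

By Proposition \ref{p.boundary} (1), every component of $\fc$ is of the form
$D_i\cap D_j$. If $\fc\ne0$, Proposition \ref{p.cnonzero} therefore applies. If
$\fc=0$, Theorem \ref{t.czero} applies, and it remains to show that $\lambda(M)$
has strong mean zero when $M\ne1$. We use the following theorem of Green, Tao,
and Ziegler (\cite[Proposition 9.1]{GT1}, whose hypotheses are proved in
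\cite{GT2,GTZ}). Given a nonempty system of integral affine-linear forms whose
linear parts are nonzero and pairwise non-proportional, the product of the
values of $\lambda$ at these forms has sum $o(X^n)$ over any convex subset of
$[-X,X]^n$. We substitute $v=a+qv'$, split the box according to the signs of
the forms, and apply this theorem.
\end{proof}

\subsection{Examples}

\begin{proof}[Proof of Corollary \ref{c.examples}]
(1) We refer to \cite{RRV} for hypergeometric motives. In odd weight, a Tate
twist of the $\ell$-adic realization, with its polarization, gives a symplectic
family on $\PP^1-\{0,1,\infty\}$ as in Example \ref{ex.geom}. Its monodromy at $1$
is a pseudo-reflection \cite[Proposition 2.10]{BH}, hence a symplectic
transvection. The corresponding $Q_i$ has dimension one. Thus $M\ne1$, and
Theorem \ref{t.linear} (1) applies to $B=v_1v_2(v_1-v_2)$.

(2) Here $B=\prod_{i<j}(v_i-v_j)$. At a general point of $v_i=v_j$ the curve
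acquires one singularity, of type $y^k=x^2$. It remains irreducible, since the
polynomial in $x$ still has a simple root. The monodromy $T$ is the identity
outside the Milnor fiber. On the first homology of the Milnor fiber it is the
square of the Milnor monodromy, whose eigenvalues are the $-\zeta$ with
$\zeta^k=1$, $\zeta\ne1$.

If $k$ is odd, the Milnor fiber has one boundary circle. Its homology is then a
direct summand of that of the curve, on which $T$ has no eigenvalue $1$, and $T$
is trivial on the complementary summand. So all the $Q_i$ vanish, and Theorem
\ref{t.linear} (2) applies.

If $k$ is even, there are two boundary circles. Their classes are opposite,
fixed by $T$, and nonzero because the complement of the Milnor fiber is
connected. A power of $T$ is a product of Dehn twists of the same sign along
these circles. So the logarithm of monodromy has rank one, with image in
$V^u$. Hence $\dim Q_i=1$, and Theorem \ref{t.linear} (1) applies.
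\end{proof}

\begin{cor}\label{c.cyclic}
Let $k\ge3$ be odd and let $d$ be a positive multiple of $k$. As $F$ runs through
the integral binary forms of degree $d$, ordered by the largest absolute value
of a coefficient, the root number of the Jacobian of $y^k=F(x,z)$ has a mean,
given by \eqref{e.mean}.
\end{cor}

\begin{proof}
Here $B$ is the discriminant, and (S) is the tail estimate of Bhargava,
Shankar, and Wang \cite{BSW} (stated in this form in
\cite[Proposition 3.2]{HSV}). A general singular fiber has one singularity, of
type $y^k=x^2$, and the monodromy is the Milnor monodromy. As above, $Q_1=0$.
We apply Theorem \ref{t.czero} (2).
\end{proof}

The last example shows that $\fc$ can cause equidistribution when there is no
Liouville factor.

\begin{example}
Let $E$ be the curve $y^2=x(x-a)(x-b)$. It has multiplicative reduction along
$a=0$, $b=0$, and $a=b$. The classes $\chi_i$, given by the tangent directions at
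the node, are $-b$, $-a$, and $a$. Thus $M=ab(a-b)$ and $\fc$ is the origin.

Let $E'$ be the quadratic twist of $E$ by $a+b$. This multiplies the three
classes by $a+b$, and adds the line $a+b=0$, along which $Q=0$. Thus $E'$ has the
same $M$, and $\fc=0$. For the abelian surface $E\times E'$ we get $M=1$ and
$\fc\ne0$, so that
\[W(E_{a,b}\times E'_{a,b})=h(a,b)\jac{a}{b}\]
with $h$ Eulerian. By Theorem \ref{t.linear} (1), this function has strong mean
zero. By Lemma \ref{l.euler} (3), it is not Eulerian. Hence the Jacobi symbols
in Theorem \ref{t.shape} cannot be absorbed into $h$.
\end{example}

\end{document}
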